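\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^2}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}

\title[Exotic surfaces surviving many stabilizations]{Exotically knotted closed
surfaces in $\CP\#2\CPb$ that survive many internal stabilizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

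\begin{abstract}
We introduce a Seiberg--Witten invariant of closed surfaces of large
self-intersection. It is preserved by diffeomorphisms of pairs, and also by
internal stabilization for as long as the surface violates an adjunction
inequality. With it we show that, for every $n$, the rational surface
$\CP\#2\CPb$ contains infinitely many topologically isotopic closed orientable
surfaces, no two of which are related by a diffeomorphism even after $n$ internal
stabilizations. The same manifold contains exotic pairs that are related by a
diffeomorphism and stay non-isotopic after $n$ internal stabilizations. It also
contains equivalent exotic $2$-spheres with simply-connected complements. Finally,
we find equivalent exotic tori in $\CP$, where the second Betti number is as small
as it can be.
\end{abstract}

\maketitle

\section{Introduction}

Finashin, Kreck and Viro \cite{FKV88} discovered that closed surfaces in a
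4-manifold can be \emph{exotic}: topologically ambient isotopic, but not smoothly
isotopic. Many further examples have come from rim surgery
\cite{FS97a,Kim06,KR08}, from blowing down spheres \cite{AKMR15}, and from real
Seiberg--Witten theory \cite{Mi23}. Once existence is known, two finer questions
arise. How small can the ambient manifold be? How far apart can two exotic surfaces
be?

Distance is measured by internal stabilization, that is, by adding handles to the
surfaces. Baykur and Sunukjian \cite{BS16} proved that homologous surfaces become
smoothly isotopic after enough handles are added, and that one handle suffices for
the standard constructions of exotic surfaces. For surfaces with boundary in $B^4$,
Guth \cite{Gu22} showed that no fixed number suffices. For closed surfaces this was
shown by Auckly \cite{Au23}, using Baraglia's adjunction inequality for families
\cite{Ba24}. Konno, Mallick and Taniguchi \cite{KMT24} obtained such examples in
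once stabilized contractible manifolds. They also found exotic pairs related by a
diffeomorphism in closed manifolds with $b_2=13$ and $14$.

In \cite{Au23,KMT24}, the obstruction that survives stabilization is a families
invariant of a diffeomorphism carrying one surface to the other. This has two
consequences. The method obstructs only isotopy, and not the existence of a
diffeomorphism of pairs. It also needs an ambient manifold that supports a
diffeomorphism with non-zero families invariant. On the other hand, the
Seiberg--Witten invariants that obstruct diffeomorphisms of pairs, such as those
used for rim surgery or those of branched covers, are typically killed by the first
handle.

The aim of this article is to construct an invariant of the pair itself that
survives many handles. It needs no diffeomorphism as input, and it is non-trivial
on a standard closed manifold with $b_2=3$.

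\subsection{Exotic surfaces and internal stabilization}

Surfaces are smooth, closed, connected and orientable.

\begin{defi}
Two surfaces in an oriented 4-manifold $X$ are \emph{equivalent} if an
orientation-preserving diffeomorphism of $X$ carries one onto the other.
\end{defi}

\begin{defi}
An \emph{internal stabilization} of $\Sigma\subset X$ is an orientable surface
obtained by surgery along an embedded 3-dimensional 1-handle, whose core may be any
arc. An \emph{$n$-fold stabilization} is the result of $n\geq0$ such operations.
\end{defi}

Our main result is the following.

\begin{theo}\label{main}
For every $m\geq2$ there are surfaces $\Sigma_0,\Sigma_1,\Sigma_2,\dots$ of genus
$\frac12(m-1)(9m-2)$ in $\CP\#2\CPb$ with the following properties.
\begin{itemize}
\item[(i)] They are all topologically isotopic.
\item[(ii)] If $r\neq r'$ and $n<m$, then no $n$-fold stabilization of $\Sigma_r$
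is equivalent to an $n$-fold stabilization of $\Sigma_{r'}$.
\end{itemize}
\end{theo}

As far as we know, these are the first exotic closed surfaces in a closed
4-manifold shown to remain \emph{inequivalent} after many internal stabilizations.
Even for isotopy, we know of no earlier example in a rational surface that needs
more than one handle. In a larger manifold the surfaces can be spheres.

\begin{theo}\label{bigspheres}
For every $n$, the manifold $2\CP\#10\CPb$ contains infinitely many topologically
isotopic $2$-spheres with simply-connected complements, no two of which have
equivalent $n$-fold stabilizations.
\end{theo}

\subsection{Equivalent exotic surfaces in small closed manifolds}

The invariant is a function on spin$^c$ structures, so it can also separate a
surface from its image under a diffeomorphism.

\begin{theo}\label{equiv}
There is a diffeomorphism $f$ of $\CP\#2\CPb$ with the following property. For
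every $m\geq2$ and $r\geq1$, the surfaces $\Sigma_r$ and $f(\Sigma_r)$ are
topologically isotopic, but for $n<m$ none of their $n$-fold stabilizations are
smoothly isotopic.
\end{theo}

The surfaces $\Sigma_r$ are cables of spheres, and these spheres are themselves
exotic.

\begin{theo}\label{spheres}
There are topologically isotopic, pairwise inequivalent $2$-spheres
$S_0,S_1,S_2,\dots$ in $\CP\#2\CPb$ with simply-connected complements. For
$r\geq1$, the spheres $S_r$ and $f(S_r)$ form an equivalent exotic pair.
\end{theo}

The difference between algebraic and geometric intersection found in \cite{KMT24}
also occurs in this closed manifold.

\begin{cor}\label{intersect}
There is a smooth $2$-sphere $H\subset\CP\#2\CPb$ that can be made disjoint from
each $S_r$ by a topological isotopy, although every smooth sphere homologous to $H$
and transverse to $S_r$ meets $S_r$ in at least $6r$ points.
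\end{cor}

In $S^4$, equivalent surfaces are isotopic, since an orientation-preserving
diffeomorphism can be isotoped to have support in a small ball. The next theorem
shows that this fails as soon as $b_2=1$. Its proof is independent of the rest of
the paper and uses only known tools. See \cite{BS26} for related work on
symmetries of knotted surfaces.

\begin{theo}\label{cp2}
There is a torus in $\CP$ that is topologically, but not smoothly, isotopic to its
complex conjugate, both being regarded as unoriented submanifolds.
\end{theo}

\subsection{The invariant}

Let $\Sigma$ have self-intersection $N>0$, and let $c$ be a spin$^c$ structure of
formal dimension $-1$. After blowing up $N$ times, $\Sigma$ has two proper
transforms of square zero, according to the orientation given to the exceptional
spheres. If $N-|c\cdot\Sigma|$ is large compared with the genus, both violate the
adjunction inequality. Stretching a neck around either one gives a metric with no
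monopoles, and we count the monopoles along a path between the two metrics. A handle
attached to $\Sigma$ misses a parallel copy of each proper transform, so it does not
change the count.

Counting monopoles between metrics stretched along surfaces is an idea of Konno
\cite{Ko16,Ko22}, building on Ruberman \cite{Ru98}, and it also underlies
\cite{Ba24}. Our contribution is to apply it to the two proper transforms of a
single surface, and to find a small example where the count can be computed. The
result extends to positive genus the blow-down invariant of spheres used in
\cite{AKMR15}.

\begin{rem}
We do not settle whether one handle always suffices in $S^4$, or in any
simply-connected closed manifold with $b_2\leq2$. Our invariant requires $b^+$ to be
positive and even for one of the two orientations. The only smaller simply-connected
homotopy type on which it is defined is that of $\CP\#\CP$, and we have no example
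there.
\end{rem}

\textbf{Organization.} Section~\ref{prelim} reviews monopole counts along paths and
a gluing theorem. In Section~\ref{inv} we define the invariant and show how to
compute it. Section~\ref{constr} constructs the surfaces by knot surgery.
Section~\ref{proofs} contains the proofs of the main theorems.

\section{Preliminaries: counting monopoles along a path}\label{prelim}

Closed 4-manifolds are oriented and simply-connected. We identify $H^2$ with $H_2$,
and spin$^c$ structures with characteristic classes. All counts are modulo $2$, and
all norms are $L^2$ norms.

\subsection{Paths of parameters}

Let $c$ be a spin$^c$ structure on $M$, of formal dimension
\[
d(c)=\tfrac14\bigl(c^2-\sigma(M)\bigr)-1-b^+(M).
\]
A \emph{parameter} $p=(g,\eta)$ consists of a metric and a real self-dual 2-form. It
determines the equations $D_A\phi=0$ and $F_A^+=q(\phi)-i\eta$. For
$x\in H^2(M;\R)$, write $x^+$ for the self-dual part of its harmonic representative,
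and set
\[
w(p)=2\pi c^+-\eta_{\mathrm{harm}}.
\]
A reducible solution exists exactly when $w(p)=0$. Let $s_-$ be the negative part of
the scalar curvature. By the Weitzenb\"ock formula there is a universal constant $C$
such that every solution satisfies
\begin{equation}\label{apriori}
\|F_A^+\|\leq\tfrac1{\sqrt8}\|s_-\|+C\|\eta\|.
\end{equation}

Suppose $b^+(M)=1$, $d(c)=0$, $c\neq0$ and $c^2\geq0$. Then $c^+\neq0$ for every
metric. The number of solutions for a generic parameter with $w(p)$ a positive
multiple of $c^+$ is the \emph{small-perturbation invariant} $\SW^0_M(c)\in\Z/2$.

Suppose instead that $b^+(M)=2$ and $d(c)=-1$. Fix $\omega\in H^2(M;\R)$ with
\begin{equation}\label{omega}
\omega\neq0,\qquad \omega^2\geq0,\qquad c\cdot\omega\geq0.
\end{equation}
Then $\omega^+\neq0$ for every metric. We call $p$ \emph{admissible} if
$w(p)\notin\R_{\leq0}\,\omega^+$, and \emph{empty} if it is admissible and has no
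solutions. Admissible parameters have no reducibles. They form a contractible space,
because the complement of a closed ray in a plane is contractible.

Given empty parameters $p_0,p_1$, let $n(p_0,p_1)\in\Z/2$ be the number of solutions
along a generic admissible path between them. As in \cite{Ru98}, this number is
independent of the path. It is additive under concatenation, and it vanishes if
$p_0$ and $p_1$ are joined by a path of empty parameters.

\subsection{Gluing along a lens space}

Let $M=W\cup_YV$, where $Y$ is a round lens space, possibly $S^3$. Attach
cylindrical ends to $W$ and $V$, and use compactly supported perturbations. Let $M_R$
denote $M$ with a neck $Y\times[0,R]$.

Write $\ind W$ for the complex $L^2$-index of the Dirac operator on $W$. Then
$\ind W+\ind V=(c^2-\sigma(M))/8$, and the irreducible solutions on $W$ have formal
dimension $2\ind W-1-b^+(W)$. Fr{\o}yshov's inequality \cite{Fr96} says that
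\begin{equation}\label{froyshov}
b^+(V)=0\quad\Longrightarrow\quad\ind V\leq0.
\end{equation}
The $L^2$ harmonic 2-forms on $W$ represent $H^2(W;\R)$, and likewise for $V$. As
$R\to\infty$, the harmonic forms of $M_R$ converge to the direct sum of these two
spaces.

\begin{theo}\label{gluing}
Assume $b^+(W)=\ind W=1$, $\ind V=0$ and $b^+(V)\leq1$. Take a generic parameter on
$W$ without reducibles, with finite moduli space $\cM_W$. On $V$ take a generic
parameter if $b^+(V)=0$, and a generic path of parameters if $b^+(V)=1$. Then the
parametrized moduli space $\cM_V$ is a finite set of reducibles, one for each zero of
$w$. For large $R$, the parametrized moduli space of the glued family on $M_R$ is
regular and in bijection with $\cM_W\times\cM_V$.
\end{theo}

This is the unobstructed case of gluing along a neck of positive scalar curvature;
see \cite[Chapter 4]{Ni00} and \cite{FS97b}, and \cite{BK20} and
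\cite[Chapter 24]{KM07} for gluing in families. We recall why that case applies.

The only solution on $Y$ is the flat connection. It is non-degenerate, and there are
no non-constant trajectories on $\R\times Y$. Solutions on $M_R$ therefore converge,
as $R\to\infty$, to pairs of solutions on $W$ and $V$. The parametrized irreducible
solutions on $V$ have dimension $-1$, so there are none. At each reducible on $V$,
the Dirac operator has index zero and is generically invertible. When $b^+(V)=1$,
the remaining one-dimensional cokernel is filled by the direction of the path, since
$w$ vanishes transversely. Both solutions are thus regular, and the circle of gluing
parameters is absorbed by the stabilizer of the reducible. So each pair glues to
exactly one solution.

\section{An invariant of surfaces of large self-intersection}\label{inv}

For a surface $A$, put $\chi_-(A)=\max\{0,2g(A)-2\}$.

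\subsection{Barriers}

Let $b^+(M)=2$ and $d(c)=-1$, and let $\omega$ satisfy \eqref{omega}.

\begin{defi}
A \emph{barrier} is an oriented surface $A\subset M$ with
\[
A^2=0,\qquad\omega\cdot A=0,\qquad|c\cdot A|>\chi_-(A).
\]
A \emph{neck of length $L$} around $A$ is a collar of the boundary of a tubular
neighborhood of $A$ that is isometric to $A\times S^1\times[0,L]$. Here $A$ has
constant curvature and unit area, and $S^1$ has unit length.
\end{defi}

The following estimate is the one behind the Thom conjecture \cite{KM94}; compare
\cite{Ko22}.

\begin{lem}\label{estimate}
Let $A_1,A_2$ be barriers and $\Lambda>0$. There is a constant $L_0$, depending only
on $\Lambda$, $c^2$ and the two genera, with the following property. Suppose $g$ has
disjoint necks of lengths $L_1,L_2\geq0$ around $A_1,A_2$, with $L_1+L_2\geq L_0$.
Suppose $\|\eta\|\leq\Lambda$, and $\|s_-\|\leq\Lambda$ on the complement of the
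necks. Then $(g,\eta)$ is empty.
\end{lem}

\begin{proof}
For a closed real 2-form $\alpha$, the Cauchy--Schwarz inequality on the slices of
the necks gives
\begin{equation}\label{neck}
\sum_iL_i\,([\alpha]\cdot A_i)^2\leq\|\alpha\|^2=2\|\alpha^+\|^2-[\alpha]^2.
\end{equation}
Suppose there is a solution, and take $\alpha=iF_A$, which represents $2\pi c$. On
the $i$-th neck we have $s_-=4\pi\chi_-(A_i)$. So \eqref{apriori} and \eqref{neck}
give
\[
4\pi^2\sum_iL_i(c\cdot A_i)^2\leq4\pi^2\sum_iL_i\,\chi_-(A_i)^2
+O\bigl(1+\sqrt{L_1+L_2}\bigr).
\]
Since $(c\cdot A_i)^2\geq\chi_-(A_i)^2+1$, this bounds $L_1+L_2$.

Suppose next that $w(g,\eta)=-\lambda\omega^+$ with $\lambda\geq0$. Let $\alpha$ be
the harmonic form in the class $2\pi c+\lambda\omega$. Then
$\alpha^+=\eta_{\mathrm{harm}}$ and $[\alpha]\cdot A_i=2\pi\,c\cdot A_i$. Also
$[\alpha]^2\geq4\pi^2c^2$ by \eqref{omega}. Hence \eqref{neck} gives
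$4\pi^2(L_1+L_2)\leq2\Lambda^2-4\pi^2c^2$.
\end{proof}

We write $p(A)$ for any parameter that satisfies the hypotheses of
Lemma~\ref{estimate}, for some $\Lambda$, with a single neck around $A$.

\begin{lem}\label{disjoint}
If two barriers $A,A'$ are disjoint or equal, then $n(p(A),p(A'))=0$ for all choices
of $p(A)$ and $p(A')$.
\end{lem}

\begin{proof}
We join the parameters through empty ones.

First suppose that the two necks lie along the same collar, with the same product
structure. Scale the perturbations to zero, make the necks very long, and
interpolate between the metrics outside the neck. The interpolation is a compact
family, so Lemma~\ref{estimate} applies throughout.

Next suppose that the two collars are disjoint. Choose a metric that is a product on
both, and insert necks of lengths $(1-t)L$ and $tL$ for $t\in[0,1]$. For large $L$
these parameters are empty. The first case connects the two ends to $p(A)$ and
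$p(A')$.

In general, pass through collars around much thinner tubular neighborhoods of $A$
and $A'$, and apply the second case at each step.
\end{proof}

\subsection{Definition and invariance}

Let $b^+(X)=2$, and let $\Sigma\subset X$ be an oriented surface with
$N=\Sigma^2>0$. For a spin$^c$ structure $c$, let
\[
\omega(c)=c-\frac{c\cdot\Sigma}{N}\,[\Sigma]
\]
be its projection to $[\Sigma]^\perp$. We say that $c$ is \emph{allowed} for $\Sigma$
if
\begin{equation}\label{allowed}
d(c)=-1,\qquad\omega(c)\neq0,\qquad\omega(c)^2\geq0,\qquad
N-|c\cdot\Sigma|>\chi_-(\Sigma).
\end{equation}

Choose $N$ disjoint balls, each meeting $\Sigma$ in a standard disk, and blow up
once in each. This gives $\widehat X=X\#N\CPb$ with exceptional spheres $E_i$. Using
fixed local models, tube $\Sigma$ to all the $E_i$ with one orientation or with the
other. We obtain surfaces $\Sigma^+$ and $\Sigma^-$ with the same genus as $\Sigma$.
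Setting $\widehat c=c+\sum E_i$, we have
\[
[\Sigma^\pm]=[\Sigma]\mp\sum E_i,\qquad(\Sigma^\pm)^2=0,\qquad
\widehat c\cdot\Sigma^\pm=c\cdot\Sigma\pm N.
\]
Moreover $d(\widehat c)=-1$ and $\widehat c\cdot\omega(c)=\omega(c)^2\geq0$. So if
$c$ is allowed, then $\Sigma^+$ and $\Sigma^-$ are barriers for
$(\widehat X,\widehat c,\omega(c))$.

\begin{defi}
For $c$ allowed, set $\cI(\Sigma,c)=n\bigl(p(\Sigma^+),p(\Sigma^-)\bigr)\in\Z/2$.
\end{defi}

\begin{prop}\label{invariance}
The number $\cI(\Sigma,c)$ is well defined and has the following properties.
\begin{itemize}
\item[(i)] If $f\colon X\to X'$ is an orientation-preserving diffeomorphism, then
$\cI(f(\Sigma),f_*c)=\cI(\Sigma,c)$.
\item[(ii)] If $\Sigma'$ is an internal stabilization of $\Sigma$ and $c$ is allowed
for $\Sigma'$, then $\cI(\Sigma',c)=\cI(\Sigma,c)$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma~\ref{disjoint}, the choices of $p(\Sigma^\pm)$ do not matter. Since
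$\Sigma$ is connected, any two systems of balls are related by an ambient isotopy
preserving $\Sigma$. This isotopy induces a diffeomorphism of the blow-ups that
respects $\Sigma^\pm$, $\widehat c$ and $\omega(c)$. So $\cI$ is well defined, and
(i) follows.

For (ii), note that $c$ is also allowed for $\Sigma$. Choose the balls away from the
handle. The normal bundle of $\Sigma^+$ is trivial, so it has a nowhere zero section
that points away from the handle along its two feet. A small push-off of $\Sigma^+$
along this section is a barrier disjoint from both $\Sigma^+$ and $(\Sigma')^+$.
Lemma~\ref{disjoint} then gives $n(p(\Sigma^+),p((\Sigma')^+))=0$. The same holds
for the minus sign, and the claim follows by additivity.
\end{proof}

\subsection{Computing the invariant}

\begin{prop}\label{compute}
Let $X=W\cup_YP$ and $Z=W\cup_YQ$, where $Y$ is a lens space, $b^+(W)=b^+(P)=1$ and
$b^+(Q)=0$. Let $\Sigma\subset P$, and let $c$ be allowed for $\Sigma$. Let $c_Z$ be
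a spin$^c$ structure on $Z$ that agrees with $c$ on $W$. Assume that:
\begin{itemize}
\item[(a)] in real cohomology, $c|_P$ is a multiple of $[\Sigma]$ and $c_Z|_Q=0$;
\item[(b)] $\ind P=\ind Q=0$.
\end{itemize}
Then $\cI(\Sigma,c)=\SW^0_Z(c_Z)$.
\end{prop}

\begin{proof}
By (a), both $\omega=\omega(c)$ and $c_Z$ equal the real class $c|_W$. Since
$d(c)=-1$ and $b^+(X)=2$, the Dirac index of $X$ is $1$. Hence $\ind W=1$.

Choose a metric on $W$. Since $\omega\neq0$ and $\omega^2\geq0$, the self-dual part
$\omega_W^+$ is non-zero. Choose a small generic perturbation, so that $w$ is a
positive multiple of $\omega_W^+$. Let $\cM_W$ be the resulting moduli space. Gluing
to $Q$ along a long neck gives a parameter in the small-perturbation chamber of $Z$.
Theorem~\ref{gluing} therefore gives $\#\cM_W=\SW^0_Z(c_Z)$.

Now let $\widehat P=P\#N\CPb$, so that $b^+(\widehat P)=1$ and $\ind\widehat P=0$.
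Let $g_\pm$ be a cylindrical-end metric on $\widehat P$ with a neck of length $L$
around $\Sigma^\pm$. The neck $Y\times[0,R]$ has positive scalar curvature, so it
contributes nothing to $\|s_-\|$. We may thus fix $L$ so large that, for every $R$,
the parameter glued from $W$ and $g_\pm$ is of the form $p(\Sigma^\pm)$. This remains
true after a small perturbation on $\widehat P$.

The null classes $\Sigma^+$ and $\Sigma^-$ have product $2N>0$. So they lie in the
closure of one component of the positive cone of $H^2(\widehat P;\R)$. For a metric
on $\widehat P$, let $\theta$ be the unit self-dual harmonic form in that component.
In this paragraph $\widehat c$ denotes the restriction to $\widehat P$. We claim
that for large $L$,
\[
\widehat c\cdot\theta>0\ \text{ for }g_+,\qquad
\widehat c\cdot\theta<0\ \text{ for }g_-.
\]
Suppose the first inequality fails. Since $\Sigma^+\cdot\theta>0$, there is
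$\lambda\geq0$ such that the harmonic form $\alpha$ in the class
$\widehat c+\lambda\Sigma^+$ is anti-self-dual. Since $\widehat c\cdot\Sigma^+>0$,
inequality \eqref{neck} gives
\[
L\leq\|\alpha\|^2=-\widehat c\,^2-2\lambda\,\widehat c\cdot\Sigma^+
\leq-\widehat c\,^2,
\]
which is false for large $L$. The second inequality follows in the same way from
$\widehat c\cdot\Sigma^-<0$. Hence $w$ has an odd number of zeros along a generic
path from $g_+$ to $g_-$ with small perturbations.

Glue this path to the fixed parameter on $W$. As $R\to\infty$, the form $\omega^+$
converges to $(\omega_W^+,0)$, and the $W$-component of $w$ converges to a positive
multiple of $\omega_W^+$. The convergence is uniform along the path, so the glued
path is admissible for large $R$. By Theorem~\ref{gluing}, the number of solutions
along it is an odd multiple of $\#\cM_W$.
\end{proof}

The next lemma is needed only for Theorem~\ref{bigspheres}.

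\begin{lem}\label{finite}
For a given $\Sigma$, only finitely many allowed classes $c$ satisfy
$c\cdot\Sigma=c^2=0$ and $\cI(\Sigma,c)=1$.
\end{lem}

\begin{proof}
For these classes $\omega(c)=c$ and $\widehat c\,^2=-N$. The constant in
Lemma~\ref{estimate} is the same for all of them, so we can choose unperturbed
parameters $p(\Sigma^\pm)$ that work for all of them. Join these by a path of
metrics. If $\cI(\Sigma,c)=1$, then some metric on the path either has a solution or
is not admissible.

In the first case \eqref{apriori} bounds $\|\widehat c^{\,+}\|$, and hence
$\|\widehat c\|$. In the second case $(2\pi+\lambda)c+2\pi\sum E_i$ is
anti-self-dual for some $\lambda\geq0$. Its square is $-4\pi^2N$, so its norm is
bounded. Either way $c$ lies in a fixed bounded subset of $H^2(X;\Z)$.
\end{proof}

\section{Surfaces out of knot surgery}\label{constr}

\subsection{The model}

Let $\mathbb F_9$ be the ninth Hirzebruch surface, with fiber $F$ and disjoint
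sections $S$ and $S_\infty$ of squares $9$ and $-9$. Put
\[
X=\CP\#\mathbb F_9\cong2\CP\#\CPb.
\]
This is $\CP\#2\CPb$ with the orientation reversed. Reversing the orientation does
not affect any statement in the introduction, so we work with $X$.

Let $P$ be a tubular neighborhood of $S$, and let $W$ be the closure of its
complement. Thus $W$ is the connected sum of $\CP$ and a tubular neighborhood of
$S_\infty$. It is simply-connected, with lens space boundary.

Let $T\subset W$ be the torus obtained as the connected sum of a smooth cubic in
$\CP$ with $S_\infty$. It meets $F$ transversely in one point. If $H$ is a line in
$\CP$, then $S^\perp=\langle H,S_\infty\rangle$. The isotropic vectors of $S^\perp$
are the multiples of the two primitive classes
\[
T=3H+S_\infty,\qquad T'=-3H+S_\infty.
\]

Take the cubic close to a cuspidal one. The connected sum of the cuspidal cubic with
$S_\infty$ is a cuspidal sphere of square zero, so $T$ is a regular fiber of a cusp
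neighborhood in $W$. Hence there are curves $a,b\subset T$, meeting once, that bound
vanishing disks of framing $-1$. These disks are disjoint from $F$, and their
interiors are disjoint from $T$. Write $a,b$ also for the corresponding curves in the
3-torus $\partial\nu T$, and $\mu$ for the meridian of $T$. Then $a$ and $b$ are
null-homotopic in $W\setminus T$.

\begin{lem}\label{disk}
For some integer $j$, the linear curve $\gamma=a+j\mu$ in $\partial\nu T$ bounds an
embedded disk $D\subset X\setminus\operatorname{int}\nu T$ whose framing is the linear
framing of $\gamma$.
\end{lem}

\begin{proof}
Start with the vanishing disk bounded by $a\subset T$. A boundary twist
\cite[\S1.3]{FQ90} changes its framing to $0$. The disk stays embedded, and acquires
one interior intersection with $T$. Remove this point by tubing into $F$ along an arc
in $T\setminus a$. Since $F^2=0$, the result is an embedded disk of framing $0$ whose
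interior misses $T$. It meets the boundary of a thin $\nu T$ in a push-off of $a$.
\end{proof}

The disk $D$ meets $S$, since it runs over $F$. It will undo the knot surgery in $X$,
but it is not available in $W$.

\subsection{The surgery}

Let $K\subset S^3$ be a knot with exterior $E_K$, meridian $\mu_K$ and longitude
$\lambda_K$. Define
\[
X_K=(X\setminus\operatorname{int}\nu T)\cup(S^1\times E_K)=W_K\cup P
\]
using the linear gluing map
\[
\lambda_K\mapsto\mu,\qquad\mu_K\mapsto\gamma,\qquad
S^1\times\{\mathrm{pt}\}\mapsto\pm(b-\gamma).
\]
The sign is chosen to match orientations. For the unknot $U$ we recover $X$. The
standard degree-one map $E_K\to E_U$ gives a map $X_K\to X$ that is the identity
outside the surgery region. We use it to identify the homology groups and
intersection forms of $X_K$ and $X$, and those of $W_K$ and $W$.

\begin{lem}\label{homeo}
The manifold $W_K$ is simply-connected. There is a homeomorphism
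$\varphi_K\colon X_K\to X$ that is the identity on $P$ and on homology.
\end{lem}

\begin{proof}
In $\pi_1(W_K)$ we have $b=1$, so $\mu_K$ equals the circle factor or its inverse.
Thus $\mu_K$ is central in the image of $\pi_1(E_K)$, and that image is abelian.
Hence $\mu=\lambda_K=1$, and then $\mu_K=a\mu^j=1$. So $\pi_1(S^1\times E_K)$ has
trivial image. Since $\mu$ normally generates $\pi_1(W\setminus T)$, we get
$\pi_1(W_K)=1$.

We now apply Boyer's theorem \cite{Bo86}. For smooth simply-connected 4-manifolds
bounded by a rational homology sphere, it says that an isometry of intersection forms
compatible with a given boundary homeomorphism is induced by an extension of that
homeomorphism. Our isometry is compatible with the identity of $\partial W$, because
it is induced by a map $W_K\to W$ that is the identity on the boundary.
\end{proof}

The next proof is a version of the dissolving arguments of Gompf \cite{Go91} and
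Baykur \cite{Bay18}.

\begin{lem}\label{dissolve}
There is a diffeomorphism $\psi_K\colon X_K\to X$ that is the identity on homology.
\end{lem}

\begin{proof}
Let $\iota_K\colon T^2\times D^2\to S^1\times S^3$ be the product of $S^1$ with the
Seifert-framed tubular neighborhood of $K$. Let $T^2_\circ$ be the torus minus a
disk. A neighborhood of $D$ is a 2-handle attached to $S^1\times E_K$ along $\mu_K$,
with the linear framing. Its union with $S^1\times E_K$ is therefore the exterior of
$\iota_K(T^2_\circ\times D^2)$ in $S^1\times S^3$. The rest of $X_K$, and the gluing
map expressed through $\iota_K$, are independent of $K$. So it suffices to show that
$\iota_K$ and $\iota_U$ are isotopic on $T^2_\circ\times D^2$.

Arrange that $K$ and $U$ agree, with their framings, along an arc $I$. Then the two
embeddings agree on $S^1\times I\times D^2$. What remains of $T^2_\circ\times D^2$ is
a single 1-handle. Its two cores are homotopic arcs in $S^1\times B^3$, so they are
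isotopic. Its two framings agree in $\pi_1SO(3)=\Z/2$, because a crossing change
alters the Seifert framing by two twists. Hence $X_K\cong X$.

Finally, $X\cong\CP\#(S^2\times S^2)$. By Wall \cite{Wa64}, every automorphism of its
intersection form is induced by a diffeomorphism, so we can correct the action on
homology.
\end{proof}

\subsection{Closing up with a negative-definite piece}

The connected sum of the nine exceptional spheres in $\#9\CPb$ is a sphere of square
$-9$. Let $Q$ be its exterior, and identify its neighborhood with that of $S_\infty$.
Then
\[
Z=W\cup Q=\CP\#9\CPb,
\]
and $T$ represents the anticanonical class. A push-off of an exceptional sphere meets
$T$ once, so $\pi_1(Z\setminus T)=1$. The manifold $Z_K=W_K\cup Q$ is obtained from
$Z$ by knot surgery along $T$.

For $r\geq0$, let $K_r$ be the $(2,2r+1)$ torus knot, so that $K_0=U$. We write the
subscript $r$ in place of $K_r$.

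\begin{lem}\label{sw}
Let $B_r$ be the set of classes $x\in\{kT,\,kT':k\text{ odd}\}$ with
$\SW^0_{Z_r}(x)=1$. Then $B_0=\emptyset$. For $r\geq1$, the set $B_r$ consists of
multiples $kT$ with $|k|\leq2r-1$, and it contains $(2r-1)T$.
\end{lem}

\begin{proof}
We have $T'\cdot T\neq0$, and a parallel copy of the torus $T$ lies in $Z_r$. By the
first half of the proof of Lemma~\ref{estimate}, the unperturbed equations for $kT'$
have no solution once the neck around this torus is long. So $\SW^0_{Z_r}(kT')=0$.

Consider the chamber that is the small-perturbation chamber for positive multiples of
$T$, and put $t=\exp(2T)$. Positive scalar curvature and wall-crossing show that, in
this chamber, the invariants of $Z$ on $T^\perp$ form the series
$\sum_{i\geq0}t^{-i-1/2}$ modulo $2$. By the knot surgery formula for $b^+=1$
\cite[Section 5]{FS98}, the series for $Z_K$ is obtained by multiplying by
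$\Delta_K(t)=\sum a_it^i$. Hence
\[
\SW^0_{Z_K}(kT)=\sum_{i>k/2}a_i\qquad\text{for odd }k>0.
\]
The polynomial $\Delta_{K_r}$ is monic with top degree $r$. This gives the claim for
$k>0$, and charge conjugation gives it for $k<0$.
\end{proof}

\section{Proofs of main theorems}\label{proofs}

\subsection{Surfaces in $\CP\#2\CPb$}

Fix $m\geq2$. Consider an oriented surface $\Sigma$ in $X$ or $X_r$ with
\begin{equation}\label{range}
[\Sigma]=\pm mS,\qquad\chi_-(\Sigma)<9m^2-9m.
\end{equation}
Here $d(c)=-1$ means $c^2=9$. If in addition $\omega(c)^2=0$, then $c\cdot S=\pm9$.
The characteristic classes satisfying both conditions are exactly
\[
c=\pm S+x,\qquad x\in\{kT,\,kT':k\text{ odd}\},
\]
and $\omega(c)=x$. By \eqref{range}, all of them are allowed for $\Sigma$. Define
\[
\cB(\Sigma)=\{\omega(c):\ c^2=9,\ \omega(c)^2=0,\ \cI(\Sigma,c)=1\}\subset S^\perp.
\]
By Proposition~\ref{invariance}, this set is natural under diffeomorphisms. It is
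unchanged by internal stabilizations for as long as \eqref{range} holds.

\begin{prop}\label{B}
If $\Sigma\subset P\subset X_r$ satisfies \eqref{range}, then $\cB(\Sigma)=B_r$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{compute} to $c=\pm S+x$ on $X_r$ and $c_Z=x$ on $Z_r$.
These classes have the same restriction to the simply-connected manifold $W_r$, so
they define the same spin$^c$ structure there. Condition (a) is clear.

For (b), note that $H_1(Q)=0$ and $c_Z|_Q=0$. So the spin$^c$ structure on $Q$ is the
restriction of the class $\sum_{i=1}^9E_i$ on $\#9\CPb$, whose Dirac index is zero.
Both $Q$ and its complement in $\#9\CPb$ are negative definite, so \eqref{froyshov}
forces $\ind Q=0$. The Dirac indices of $X_r$ and $Z_r$ are $(9-1)/8=1$ and
$(0+8)/8=1$. Hence $\ind P=\ind Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Regard $P$ as a disk bundle in $\mathcal O(9)\to\mathbb CP^1$. Let $C_m\subset P$ be
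the curve $y^m=h(z)$, where $h$ is a small polynomial of degree $9m$ with simple
roots. It represents $mS$. By the Riemann--Hurwitz formula,
\[
2g(C_m)-2=-2m+9m(m-1)=9m^2-11m,
\]
so its genus is $\frac12(m-1)(9m-2)$. Put $\Sigma_r=\psi_r(C_m)\subset X$.

The homeomorphism $\psi_r\varphi_r^{-1}$ of $X$ acts trivially on homology. It is
therefore topologically isotopic to the identity, by Perron and Quinn
\cite{Pe86,Qu86,GGHKP}. It carries $C_m$ to $\Sigma_r$, which proves (i).

Let $\Sigma_r'$ be an $n$-fold stabilization of $\Sigma_r$ with $n<m$. Then
\[
\chi_-(\Sigma_r')=9m^2-11m+2n<9m^2-9m.
\]
So Propositions~\ref{invariance} and~\ref{B} give $\cB(\Sigma_r')=B_r$, for either
orientation of $\Sigma_r'$. A diffeomorphism carrying $\Sigma_r'$ to $\Sigma_{r'}'$
thus induces an automorphism of $H_2(X;\Z)$ carrying $B_r$ to $B_{r'}$. By
Lemma~\ref{sw}, $B_0$ is empty, and for $r\geq1$ the largest divisibility of an
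element of $B_r$ is $2r-1$. Hence $r=r'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equiv}]
Isotope complex conjugation on $\CP$ to be the identity on the connected sum ball,
and extend it by the identity over $\mathbb F_9$. This defines $f$. It fixes $P$
pointwise and satisfies $f_*T=T'$. Since $\Sigma_r$ is topologically isotopic to
$C_m$, its image $f(\Sigma_r)$ is topologically isotopic to $f(C_m)=C_m$, and hence
to $\Sigma_r$.

Let $n<m$. An $n$-fold stabilization of $\Sigma_r$ has $\cB=B_r\subset\Z T$, while
one of $f(\Sigma_r)$ has $\cB=f_*B_r\subset\Z T'$. For $r\geq1$ these sets are
different. Smoothly isotopic surfaces have the same set $\cB$, so the stabilizations
are not smoothly isotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spheres}]
Put $S_r=\psi_r(S)$. Its exterior $W_r$ is simply-connected. As above, $S_r$ and
$f(S_r)$ are topologically isotopic to $S$.

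Suppose a diffeomorphism $u$ carries $S_r$ to $S_{r'}$. By uniqueness of tubular
neighborhoods, we may assume that it carries $\psi_r(P)$ to $\psi_{r'}(P)$.
Proposition~\ref{B} applies to $\psi_r(C_2)$ and to its image under $u$, so
$u_*B_r=B_{r'}$. Hence $r=r'$.

If $S_r$ were smoothly isotopic to $f(S_r)$, there would be such a $u$ with $r'=r$
and $u_*=f_*$. For $r\geq1$ this contradicts $f_*B_r\neq B_r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intersect}]
Take $H$ to be the line in the summand $\CP$. It is disjoint from $S$, which is
topologically isotopic to $S_r$.

Let $r\geq1$, and suppose that a sphere homologous to $H$ meets $S_r$ transversely in
$2\ell$ points. Tubing it to itself along disjoint arcs in $S_r$ gives a surface of
genus $\ell$ in $W_r\subset Z_r$, in the class $H$. Since
$\SW^0_{Z_r}((2r-1)T)=1$, the adjunction inequality for $b^+=1$ \cite{LL95} gives
\[
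\max\{0,2\ell-2\}\geq H^2+(2r-1)\,T\cdot H=6r-2.
\]
Thus $2\ell\geq6r$.
\end{proof}

\subsection{Spheres surviving many stabilizations}

\begin{proof}[Proof of Theorem~\ref{bigspheres}]
For odd $q\geq3$, let $D_q$ be the Dolgachev surface with multiplicities $2$ and $q$.
It is homeomorphic to $Z=\CP\#9\CPb$. Its canonical class $\kappa_q$ has square zero
and divisibility $q-2$, and $\SW^0_{D_q}(\kappa_q)=1$. By \cite{Mo77,Wa64},
\[
D_q\#(S^2\times S^2)\cong Z\#(S^2\times S^2)\cong2\CP\#10\CPb.
\]
By \cite{Wa64}, we can choose the first diffeomorphism to induce the same map on
homology as a homeomorphism that is the identity on the summand $S^2\times S^2$.

Let $G$ be the graph of a map of degree $n+1$ in that summand, and let $G_q$ be its
image in $Z\#(S^2\times S^2)$. The spheres $G_q$ have simply-connected complements,
since $G$ has a dual sphere. They are topologically isotopic by
\cite{Pe86,Qu86,GGHKP}.

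We have $G^2=2n+2$. So every characteristic class with $c\cdot G=c^2=0$ is allowed for
every surface of genus at most $n$ in the class $\pm G$. For such a surface $\Sigma$,
let $\delta(\Sigma)$ be the largest divisibility of one of these classes with
$\cI(\Sigma,c)=1$, for either orientation of $\Sigma$. It is finite by
Lemma~\ref{finite}. By Proposition~\ref{invariance}, it depends only on the
equivalence class of $\Sigma$, and it takes the same value on $G_q$ and on its
$n$-fold stabilizations.

Proposition~\ref{compute}, with $Y=S^3$ and $Q=B^4$, gives $\cI(G,\kappa_q)=1$ in
$D_q\#(S^2\times S^2)$. Hence $\delta(G_q)\geq q-2$, and $\delta(G_q)$ takes
infinitely many values.
\end{proof}

\subsection{Equivalent exotic tori in $\CP$}

\begin{proof}[Proof of Theorem~\ref{cp2}]
Start with a smooth cubic defined over $\R$. Perform successive $1$-twist rim
surgeries \cite{Kim06} with the knots $K_1,K_2,K_3$, along curves in the classes
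$(1,0)$, $(0,1)$ and $(1,1)$. Call the resulting torus $\Sigma$.

The complement of the cubic has fundamental group $\Z/3$. By \cite{KR08}, $1$-twist
rim surgery preserves the homeomorphism type of a pair whose complement has finite
cyclic group. The cubic is invariant under conjugation, so the homeomorphism can be
taken to act trivially on homology. Hence $\Sigma$ and its conjugate are both
topologically isotopic to the cubic.

Suppose they are smoothly isotopic. Then some diffeomorphism $u$ of $(\CP,\Sigma)$
acts as $-1$ on $H_2(\CP)$, and so reverses the orientation of $\Sigma$. After an
isotopy, $u$ is complex conjugation near each of nine points of $\Sigma$. Blow up
these points, remove a neighborhood of the proper transform, and glue in the
complement of a fiber in $E(1)$. Call the result $M$. Every orientation-preserving
diffeomorphism of $T^3$ extends over that fiber complement \cite[\S8.3]{GS99}. So $u$
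induces a diffeomorphism of $M$.

The manifold $M$ is obtained from a $K3$ surface by knot surgeries on three disjoint
rim tori. Their classes $R_1$, $R_2$ and $R_3=R_1+R_2$ span a lattice of rank two. By
\cite{FS98,Ta01}, the integral Seiberg--Witten invariant of $M$ is
\[
\pm\prod_{i=1}^3\Delta_{K_i}\bigl(\exp(2R_i)\bigr).
\]
Its Newton polygon is a hexagon whose edges are $\pm4iR_i$ for $i=1,2,3$. These have
different divisibilities, so $u$ preserves each $\pm R_i$. Since $R_3=R_1+R_2$, it
acts on the lattice as $\pm\mathrm{id}$. But up to sign this action is the action of
$u$ on $H_1(\Sigma)$, which has determinant $-1$. This is a contradiction.
\end{proof}

\end{document}
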